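\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Extensive chaos for the FPUT chain]{Extensive chaos for the Fermi--Pasta--Ulam--Tsingou chain in a weak heat bath}
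\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fermi--Pasta--Ulam--Tsingou (FPUT) chain with a convex quartic potential, coupled to a Langevin heat bath with small friction $\gamma$, is extensively chaotic at every positive temperature. For any $\sigma>1/2$, any $\gamma$ below a threshold independent of the number $N$ of particles, and any $N\geq(\log 1/\gamma)^3$, the sum of the positive Lyapunov exponents is at least $N\gamma^\sigma$. Moreover, at least $N\gamma^\sigma$ exponents are bounded below by $\gamma^\sigma$. No parameter of the Hamiltonian is assumed to be small or large. The bound comes from rare events, in which an unstable breather appears in the thermal state. An inequality for determinants, combined with spectral averaging, shows that the contributions of these events add up.

\noindent\textbf{Keywords}: FPUT chain, Lyapunov spectrum, thermodynamic limit, Langevin dynamics, discrete breathers

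\noindent\textbf{MSC}: 37H15, 37K60, 60H10, 82C31
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the Fermi--Pasta--Ulam--Tsingou (FPUT) chain in a heat bath,
\begin{equation}\label{chain}
dq_n=p_n\,dt,\qquad dp_n=\big(U'(r_{n+1})-U'(r_n)-\gamma p_n\big)dt+\sqrt{2\gamma\theta}\,dB_n,\qquad 1\leq n\leq N,
\end{equation}
and we show that for small $\gamma$ both the number and the sum of its positive Lyapunov exponents are proportional to $N$. We begin with the setting and the background of the problem.

In \eqref{chain}, $r_n=q_n-q_{n-1}$, the $B_n$ are independent Brownian motions, $\theta>0$ is the temperature, and $\gamma>0$ is the friction. The left end is fixed, $q_0=0$. A constant force $F\in\RR$ acts on the right end, that is, $U'(r_{N+1})$ stands for $F$. The potential is
\begin{equation}\label{pot}
U(r)=\frac{r^2}{2}+\alpha\frac{r^3}{3}+\beta\frac{r^4}{4},\qquad \alpha^2<3\beta ,
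\end{equation}
where the condition on the coefficients means that $\beta>0$ and $U''>0$. Equation \eqref{chain} generates a global stochastic flow. Its unique stationary measure is the Gibbs measure (see \cite{MSH})
\[
\mu(dr\,dp)\ \propto\ \prod_{n=1}^N\exp\Big(-\frac1\theta\Big(\frac{p_n^2}2+U(r_n)-Fr_n\Big)\Big)dr_n\,dp_n .
\]
By the multiplicative ergodic theorem, the linearization along the stationary solution has deterministic Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_{2N}$. They satisfy $\lambda_i+\lambda_{2N+1-i}=-\gamma$.

A large system is called \emph{extensively chaotic} if the sum of its positive exponents, which is the expression in Pesin's entropy formula, is proportional to its size. This picture goes back to Ruelle \cite{Ruelle}. For the FPUT chain without a bath it was observed numerically by Livi, Politi, and Ruffo \cite{LPR}, and it was discussed by Eckmann and Wayne \cite{EW} by means of random matrices. See also \cite{Sinai}, and \cite{BPP,PF} for recent computations. For hard spheres the geometry of collisions gives access to the entropy per unit volume \cite{SC}. No such structure is known for oscillator chains.

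Noise makes Lyapunov exponents more tractable, but the friction that accompanies it contracts the phase space. For example, all exponents of the harmonic chain in a bath are negative, and trajectories of molecular dynamics that are driven by the same Langevin noise may synchronize \cite{UAV}.

The known positivity results in this direction concern a fixed dimension. For \eqref{chain} with $N=1$ and $\alpha=F=0$, Baxendale \cite{Bax}, building on \cite{BG}, proved that $\lambda_1\sim c\gamma^{1/3}$ as $\gamma\to0$. Bedrossian, Blumenthal, and Punshon-Smith \cite{BBPS} used Fisher information to prove $\lambda_1>0$ for weakly damped systems such as Lorenz 96. The dimension there can be large, but the admissible damping depends on it. See \cite{KPS,LLZ} for further developments. Blumenthal, Xue, and Yang \cite{BXY} estimated all the exponents of $N$ randomly perturbed coupled standard maps, when the nonlinearity is large in terms of $N$. They point out that it would be of interest to fix the parameters and let $N\to\infty$. We are not aware of an earlier proof of extensivity for the FPUT chain in a Langevin bath. Our main result provides one.

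\begin{Thm}\label{thm:main}
Assume \eqref{pot}, and fix $\theta>0$, $F\in\RR$, and $\sigma>\frac12$. There is $\gamma_0>0$ such that for all $0<\gamma<\gamma_0$ and all $N\geq(\log 1/\gamma)^3$,
\[
\sum_{\lambda_i>0}\lambda_i\ \geq\ \sum_{i=1}^N\lambda_i\ \geq\ \gamma^{\sigma}N .
\]
\end{Thm}

The theorem has no perturbative parameter other than $\gamma$. In particular, we know almost nothing about the linearization in a typical part of the chain, and we rely on atypical parts instead. The chain supports a time-periodic, localized oscillation of large amplitude, the Sievers--Takeno breather \cite{ST}, which has exactly one unstable direction. We show that with probability $J^{-1-o(1)}$ the stationary solution follows this breather for long enough to amplify a perturbation by a factor $J$. The noise perturbs the linearized equation by about $\gamma^{1/2}$. When $J$ is somewhat larger than $\gamma^{-1/2}$, this prevents the rest of the trajectory from undoing the amplification. Such events have density $\gamma^{1/2+o(1)}$ in space and time, which outweighs the contraction rate $\gamma$.

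The main obstacle is to add up these contributions without any control of the Oseledets subspaces. We express the growth of volumes by a determinant in space and time, in the spirit of the Thouless formula \cite{Thouless,KS}. We then attach two absorbers to each breather. An energy identity bounds the determinant with absorbers from below by a product over all breathers. The effect of removing the absorbers is estimated by spectral averaging, a technique from the theory of random Schr\"odinger operators \cite{SW,AM,AENSS}.

Theorem \ref{thm:main} also shows that the number of unstable directions is extensive.

\begin{Cor}\label{cor}
In the setting of Theorem \ref{thm:main}, possibly with a smaller $\gamma_0$, one has $\lambda_i\geq\gamma^\sigma$ for all $i\leq\lceil\gamma^\sigma N\rceil$. Also, $\sum_{\lambda_i>0}\lambda_i\leq CN$, with $C$ independent of $N$ and $\gamma$.
\end{Cor}

\begin{proof}
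The sum $\lambda_1+\dots+\lambda_k$ is at most the expected sum of the $k$ largest singular values of the matrix of the linearized equation. For $m>1$, the $m$-th powers of all these singular values add up to at most $C_m\sum_n(1+U''(r_n))^m$. H\"older's inequality therefore gives
\[
\lambda_1+\dots+\lambda_k\leq C_mk^{1-1/m}N^{1/m},
\]
which implies the upper bound. Now fix $\sigma'\in(\frac12,\sigma)$, and let $k$ be the number of $i\leq N$ with $\lambda_i\geq\gamma^{\sigma'}/2$. By Theorem \ref{thm:main}, the left hand side is at least $\gamma^{\sigma'}N/2$. Hence $k/N\geq(\gamma^{\sigma'}/2C_m)^{m/(m-1)}$. It remains to take $m$ large and then $\gamma$ small.
\end{proof}

The exponent $\frac12$ is surely not optimal: the numerical results quoted above suggest a lower bound independent of $\gamma$. Our method does not give such a bound, and it says nothing about the deterministic chain $\gamma=0$.

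\smallskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:det} contains the inequality for determinants and the averaging lemma. The breather is constructed in Section \ref{sec:breather}, where we also study the linear equations close to it. In Section \ref{sec:prob} we estimate the probability of observing it in equilibrium. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Appendix \ref{app:speed} gives a propagation estimate, and Appendix \ref{app:hill} collects elementary facts on the purely quartic lattice.

\subsection{General notations}
\begin{itemize}
\item[$\ast$] The shift $r\mapsto r+\alpha/(3\beta)$ and a change of units reduce $U$ to
\[
V(r)=\frac{r^2}2+\frac{r^4}4 .
\]
This changes $F$ and $\theta$, and it multiplies $\gamma$ and the $\lambda_i$ by a fixed constant. From now on, $U=V$.

\item[$\ast$] We often relabel the particles by an interval $I\subset\ZZ$. For sequences on $I$ or on $\ZZ$ we set $(Dx)_n=x_n-x_{n-1}$ and $(D^*x)_n=x_n-x_{n+1}$, where entries outside $I$ are zero. The unit vectors are $\be_n$. A sequence is identified with the corresponding multiplication operator. The product $x\cdot y$ is bilinear, and $\cH=\ell^2(\ZZ)\times\ell^2(\ZZ)$ has norm $\|\cdot\|$.

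\item[$\ast$] For $\eps>0$, the \emph{rescaled variables} are $\eps q(\eps t)$, $\eps r(\eps t)$, and $\eps^2p(\eps t)$. They are again denoted by $q,r,p$, and they satisfy
\begin{equation}\label{scaled}
dr=Dp\,dt,\qquad dp=\big(-D^*V_\eps'(r)+\eps^3F\be_N-gp\big)dt+\sqrt{2\theta}\,\eta\,dB,
\end{equation}
where $V_\eps(r)=\eps^2r^2/2+r^4/4$, $g=\eps\gamma$, and $\eta=\eps^{5/2}\gamma^{1/2}$.

\item[$\ast$] Linearizations of \eqref{scaled}, and differences of its solutions, satisfy equations of the form
\begin{equation}\label{lin}
\dot z=\big(D\pi,\ -D^*W(t)\rho-g\pi\big)+h(t),\qquad z=(\rho,\pi),
\end{equation}
with a real sequence $W(t)$ and a source $h(t)$.

\item[$\ast$] Constants $C,c>0$ never depend on $N$, $I$, $\gamma$, $\eps$, or on the time $T$ introduced below.
\end{itemize}

\section{Lower bounds for the growth of volumes}\label{sec:det}

This section is linear and deterministic. We bound the growth of $N$-dimensional volumes from below by the response of the system to external forces.

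Let $Q(t)$, $0\leq t\leq t_1$, be a continuous family of complex symmetric $N\times N$ matrices, and let $f_1,\dots,f_m:[0,t_1]\to\RR^N$ be continuous. Given $0\leq j\leq m$ and $(x,c)\in\CC^N\times\CC^j$, solve
\[
\ddot\xi+Q\xi=i\sum_{k\leq j}c_kf_k,\qquad \xi(0)=x,\quad\dot\xi(0)=ix,
\]
and put
\[
y=\tfrac12\big(\xi(t_1)-i\dot\xi(t_1)\big),\qquad d_k=\int_0^{t_1}f_k\cdot\xi\,dt\quad(k\leq j).
\]
We denote by $\cD_j$ the determinant of the linear map $(x,c)\mapsto(y,c-d)$. Differentiating $\Im(\bar\xi\cdot\dot\xi)$, we obtain
\begin{equation}\label{energy}
\Im(\bar\xi\cdot\dot\xi)(t_1)=|x|^2+\Re(c\cdot\bar d)-\int_0^{t_1}\bar\xi\cdot(\Im Q)\xi\,dt .
\end{equation}
The \emph{response matrix} is $J_{kl}=\int_0^{t_1}f_k\cdot\zeta_l\,dt$, where $\ddot\zeta_l+Q\zeta_l=f_l$ and $\zeta_l(0)=\dot\zeta_l(0)=0$.

\begin{Prop}\label{prop:det}
Let $Q$ be real, and let $M$ be the matrix sending $(\xi,\dot\xi)(0)$ to $(\xi,\dot\xi)(t_1)$ for solutions of $\ddot\xi+Q\xi=0$. Then all $\cD_j$ are nonzero, and every square submatrix $J'$ of $J$ satisfies
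\begin{equation}\label{detineq}
\log\|{\wedge^N}M\|\ \geq\ \log|\det J'|-\sum_{j=1}^m\log|\Delta_j|,\qquad\text{where }\Delta_j=\frac{\cD_j}{\cD_{j-1}} .
\end{equation}
\end{Prop}

\begin{proof}
At time $t_1$ we have $4|y|^2-4\Im(\bar\xi\cdot\dot\xi)=|\xi+i\dot\xi|^2\geq0$. Thus \eqref{energy} gives
\begin{equation}\label{expand}
|y|^2+\tfrac12|c-d|^2\ \geq\ |x|^2+\tfrac12|c|^2+\tfrac12|d|^2 .
\end{equation}
In particular, $\cD_j\neq0$.

Take $j=m$. On the right of \eqref{expand} we keep only $x$, the $c_l$ for which $l$ is not a column of $J'$, and the $d_k$ for which $k$ is a row of $J'$. These are $N+m$ linear forms in $(x,c)$. Since $\partial d_k/\partial c_l=iJ_{kl}$, their determinant has modulus $|\det J'|$. If two square matrices satisfy $|A_1u|\geq|A_2u|$ for all $u$, then $|\det A_1|\geq|\det A_2|$. Each side contains $m$ forms with weight $\frac12$, and so $|\cD_m|\geq|\det J'|$.

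Finally, let $\iota x=(x,ix)/\sqrt2$, which is an isometry from $\CC^N$ into $\CC^{2N}$. Then $\cD_0=\det(\iota^*M\iota)$, whence $|\cD_0|\leq\|{\wedge^N}M\|$.
\end{proof}

The ratios $\Delta_j$ are bounded on average if $Q$ depends monotonically on a parameter.

\begin{Lem}\label{lem:avg}
Fix $j\geq1$ and $\eta>0$, and let $Q=Q(t;s)$ depend polynomially on $s\in\CC$. Assume that for $|s|\leq2\eta$ with $\Im s\geq0$, and for every continuous $\xi$,
\begin{equation}\label{diss}
\frac{\Im s}{\eta}\Big|\int_0^{t_1}f_j\cdot\xi\,dt\Big|^2\leq-\int_0^{t_1}\bar\xi\cdot(\Im Q)\xi\,dt .
\end{equation}
Then $|\Delta_j(s)|\geq1$ for these $s$, and $\eta^{-1}\int_0^\eta|\Delta_j(s)|^{1/2}ds\leq C$ with an absolute constant $C$.
\end{Lem}

\begin{proof}
When $y=0$, the left hand side of \eqref{energy} equals $-|\xi(t_1)|^2\leq0$. Hence $y=0$ and $c=d$ force $x=0$ and $c=0$. It follows that the entire function $\cD_{j-1}(s)$ has no zeros in the closed half-disc, so $\Delta_j$ is holomorphic near it.

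By the Schur complement formula, $\Delta_j=1-d_j$, where $d_j$ is evaluated on the solution with $c_j=1$, $y=0$, and $c_k=d_k$ for $k<j$. For this solution, \eqref{energy} and \eqref{diss} give
\[
-\Re d_j\geq\frac{\Im s}{\eta}|d_j|^2 .
\]
Consequently $\Re\Delta_j\geq1$ and $|\Delta_j(i\eta)|\leq2$. The function $\Re\sqrt{\Delta_j}$ is harmonic in the half-disc and dominates $|\Delta_j/2|^{1/2}$. At $i\eta$ it is at most $\sqrt2$. The harmonic measure of the half-disc, seen from $i\eta$, has density at least $c/\eta$ on $[0,\eta]$, and the claim follows.
\end{proof}

\section{An unstable breather}\label{sec:breather}

In this section we work in the rescaled variables. Breathers of lattices with homogeneous potentials were constructed by Flach \cite{Flach}. The existence and the spectral instability of the Sievers--Takeno mode in FPUT lattices were proved by Yoshimura \cite{Yoshimura}; see \cite{YD} for existence on the infinite lattice. We need in addition a polynomial bound in all the remaining directions, so we give a complete argument.

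\subsection{Construction and Floquet theory}
Let $\ddot\varphi=-\varphi^3$, $\varphi(0)=1$, $\dot\varphi(0)=0$, and let $2\tau$ be the minimal period of $\varphi$. Then $\varphi(t+\tau)=-\varphi(t)$. With the sequence $(a_n)$ of Lemma \ref{lem:profile},
\[
R^0_n(t)=(-1)^{n+1}a_n\varphi(t)
\]
solves $\ddot R=-DD^*R^3$. Put $w_n=3a_n^2$ and $K=w^{1/2}DD^*w^{1/2}$. If $\rho$ solves the equation linearized at $R^0$, then $y=w^{1/2}\rho$ solves
\begin{equation}\label{sep}
\ddot y+\varphi^2Ky=0 .
\end{equation}
This is a direct sum of Hill equations $\ddot\psi+\kappa\varphi^2\psi=0$, one for each eigenvalue $\kappa$ of $K$. By Lemma \ref{lem:profile}, these eigenvalues are
\[
\kappa_1=3>\kappa_2>1>0.64\geq\kappa_3\geq\dots>0,
\]
and the unit eigenvector $v$ for $\kappa_2$ has $v_1\neq0$. By Lemma \ref{lem:hill}, the equation with $\kappa=\kappa_2$ has a solution $\psi$ such that
\[
\psi(t+\tau)=-e^{\omega\tau}\psi(t),\qquad\omega>0,\qquad\psi(0)\neq0 .
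\]
The numbers $\tau$ and $\omega$ are absolute constants.

\begin{Prop}\label{prop:breather}
For small $\eps\geq0$, the system $\dot r=Dp$, $\dot p=-D^*V_\eps'(r)$ on $\ZZ$ has a solution $Z^\eps=(R^\eps,P^\eps)$ such that $R^\eps$ is even in $t$,
\[
Z^\eps(t+\tau)=-Z^\eps(t),\qquad|Z_n^\eps(t)|\leq Ce^{-|n|},
\]
and $R^\eps\to R^0$ uniformly as $\eps\to0$. Let $M_\eps$ be the propagator in $\cH$, over $[0,\tau]$, of \eqref{lin} with $W=W^\eps:=V_\eps''(R^\eps)$, $g=0$, and $h=0$.
\begin{enumerate}
\item The number $-e^{\omega\tau}$ is a simple eigenvalue of $M_0$, and the rest of the spectrum lies in the closed unit disc. Hence $M_\eps$ has a simple eigenvalue $-e^{\omega_\eps\tau}$ with $\omega_\eps\to\omega$, and its spectral projection $\Pi_\eps$ converges to $\Pi_0$ in norm.
\item For small $\eps>0$ and all $j\geq0$, one has $\|M_\eps^j(\Id-\Pi_\eps)\|\leq C\eps^{-1}(1+j)$.
\end{enumerate}
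\end{Prop}

\begin{proof}
\textbf{Existence.} Let $\mathcal X^k$ be the space of sequences of even $C^k$ functions with $R_n(t+\tau)=-R_n(t)$, normed by $\sup_ne^{|n|}\|R_n\|_{C^k}$. The map $(\eps,R)\mapsto\ddot R+DD^*V_\eps'(R)$ is smooth from $\RR\times\mathcal X^2$ to $\mathcal X^0$. Its derivative in $R$ at $(0,R^0)$ is $\partial_t^2+\varphi^2DD^*w$. This is an isomorphism plus a compact operator, since $w_n\to0$.

An even antiperiodic function vanishes at $\tau/2$. By \eqref{sep} and Lemma \ref{lem:hill}, the derivative therefore has trivial kernel. The implicit function theorem gives $R^\eps$, and we set $P^\eps(t)=-\int_0^tD^*V'_\eps(R^\eps)\,dt'$.

\textbf{Proof of (1).} Since $W^0=\varphi^2w$ is compact, $M_0$ is a compact perturbation of $(\rho,\pi)\mapsto(\rho+\tau D\pi,\pi)$. Thus every point of its spectrum other than $1$ is an eigenvalue of finite algebraic multiplicity. The map $(\rho,\pi)\mapsto(y,\dot y)=(w^{1/2}\rho,w^{1/2}D\pi)$ is injective on $\cH$, and it sends solutions to solutions of \eqref{sep}. By Lemma \ref{lem:hill}, the only possible eigenvalue outside the closed unit disc is $-e^{\omega\tau}$, with algebraic multiplicity at most one. It does occur, because
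\begin{equation}\label{mode}
\rho=\psi\,w^{-1/2}v=\kappa_2^{-1}\psi\,DD^*w^{1/2}v,\qquad\pi=\kappa_2^{-1}\dot\psi\,D^*w^{1/2}v
\end{equation}
is a solution in $\cH$. The last assertion holds because $M_\eps$ is real and $M_\eps\to M_0$ in norm.

\textbf{Proof of (2).} We use an invariant quadratic form, as in Krein's theory of strong stability \cite{YS}. Let $\varsigma_n>0$ be the square root of the time average of $W_n^\eps$, so that $\eps\leq\varsigma_n\leq C$. In the variables $u=\varsigma\rho$ and $\pi$, the equation becomes
\begin{equation}\label{weighted}
\dot u=\varsigma D\pi,\qquad\dot\pi=-D^*\varsigma^{-1}W^\eps u .
\end{equation}
Since $R_n^\eps(\tau/2)=0$, we have $\sup_t(R_n^\eps)^2\leq2\|R^\eps_n\|_{L^2(0,\tau)}\|\dot R^\eps_n\|_{L^2(0,\tau)}$. Hence $\varsigma_n$ and $W_n^\eps/\varsigma_n$ are at most $\eps+Ce^{-|n|}$. They converge for each $n$ as $\eps\to0$, and so they converge uniformly. The propagator $\tilde M_\eps$ of \eqref{weighted} over $[0,\tau]$ therefore converges in norm to $\tilde M_0$.

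Let $\bar m$ be the time average of $\varphi^2$. At $\eps=0$, the operator $\varsigma D=\sqrt{\bar m}\,w^{1/2}D$ is compact, and both it and its adjoint are injective. Its singular value decomposition splits \eqref{weighted} into an orthogonal sum of the planar systems
\begin{equation}\label{block}
\dot u=\sqrt{\bar m\kappa}\,\pi,\qquad\dot\pi=-\sqrt{\bar m\kappa}\,\bar m^{-1}\varphi^2u,\qquad\kappa=\kappa_1,\kappa_2,\dots
\end{equation}
By Lemma \ref{lem:hill}, the spectrum of $\tilde M_0$ has four separated parts: the two simple eigenvalues $-e^{\pm\omega\tau}$, the eigenvalue $-1$ of algebraic multiplicity two, and a compact subset of the unit circle coming from $\kappa\leq0.64$. The corresponding spectral projections of $\tilde M_\eps$ converge in norm. The powers of $\tilde M_\eps$ are bounded on the eigenspace near $-e^{-\omega\tau}$, so it remains to treat the last two parts.

One of the two eigenvalues near $-1$ equals $-1$, since $\dot Z^\eps$ solves the linearized equation. As $W^\eps$ is even in $t$, the reflection $\pi\mapsto-\pi$ conjugates $\tilde M_\eps$ to its inverse. Hence the other eigenvalue is also $-1$. On this plane, $\|\tilde M_\eps^j\|\leq C(1+j)$.

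For the last part, we associate to a real solution of \eqref{weighted} the quadratic form of its initial data
\[
\mathcal E_\eps=\int_0^\tau\big(\pi(0)\cdot\pi(t)+u(0)\cdot\varsigma^{-2}W^\eps(t)u(t)\big)dt .
\]
The time average of $\varsigma^{-2}W^\eps$ is one, and $u(t)=u(0)+\varsigma D\int_0^t\pi$. So the second term contributes
\[
\tau\|u(0)\|^2+\int_0^\tau u(0)\cdot\varsigma^{-1}W^\eps(t)D\Big(\int_0^t\pi\Big)dt,
\]
which shows that $\mathcal E_\eps\to\mathcal E_0$ in norm.

For $\eps>0$ the form is invariant under $\tilde M_\eps$. By density, it suffices to check this when $\rho(0)=Dx(0)$ with $x(0)\in\ell^2$. Then $x(t)=x(0)+\int_0^t\pi$ solves $\ddot x+D^*W^\eps Dx=0$, and $\mathcal E_\eps=x(\tau)\cdot\pi(0)-x(0)\cdot\pi(\tau)$. This is the Wronskian of the solutions $x(t+\tau)$ and $x(t)$, which does not depend on $t$.

On the block \eqref{block} we have $\sqrt{\bar m\kappa}\,\mathcal E_0=u(\tau)\pi(0)-u(0)\pi(\tau)$. For $0<\kappa<1$ this form is definite, since the propagator has no real eigenvector. For $\kappa=0$ the definition gives $\mathcal E_0=\tau(u^2+\pi^2)$. By continuity, $\mathcal E_0$ is positive definite, uniformly in $\kappa\in[0,0.64]$. Thus for small $\eps$ the form $\mathcal E_\eps$ is uniformly coercive on the last spectral subspace, and the powers of $\tilde M_\eps$ are uniformly bounded there. Returning from $u$ to $\rho$ costs a factor $C/\eps$.
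\end{proof}

\subsection{Linear equations close to the breather}
For the rest of the paper, $T$ is a large multiple of $2\tau$, and
\begin{equation}\label{param}
\eps=T^{-2/9},\qquad L=\lfloor T^2\rfloor,\qquad\gamma\leq e^{-\omega T},\qquad I\supset[-2L,2L]\cap\ZZ .
\end{equation}
The interval $I$ is finite. The symbol $o(\cdot)$ refers to $T\to\infty$, uniformly in $\gamma$ and $I$. We write
\[
\langle n\rangle=\max(1,|n|/L),\qquad\|r\|_*=\sup_{n\in I,\ 0\leq t\leq T}\langle n\rangle^{-1/2}|r_n(t)| .
\]
Fix a smooth function $0\leq\chi\leq1$ with $0<\int\chi\leq\frac12$. We require that its support is an interval in $(0,\tau)$ on which $\varphi\geq\frac12$ and $\psi(t)\psi(-t)>0$. Finally, let $\bb=(0,D^*\be_1)$.

We claim that
\begin{equation}\label{excite}
\Pi_0\bb\neq0\qquad\text{and}\qquad\Pi_0z^0(\tau)\neq0,
\end{equation}
where $z^0$ solves \eqref{lin} on $\ZZ$ with $W=W^0$, $g=0$, $h=\chi\bb$, and $z^0(0)=0$. Indeed, the Wronskian of $v\cdot w^{1/2}\rho$ with the decaying solution $\psi(-t)$ defines a left eigenvector of $M_0$ for $-e^{\omega\tau}$. In the two cases this Wronskian equals, up to sign, $\kappa_2v_1w_1^{-1/2}$ times $\psi(0)$ and $\int\chi(t)\psi(-t)dt$, respectively.

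\begin{Lem}\label{lem:tangent}
For each $\delta\in(0,\omega/20)$ there is $\delta_1\in(0,1)$ such that the following holds for large $T$. Assume that $W$ is measurable and
\begin{equation}\label{close}
|W_n(t)-W_n^0(t)|\leq\delta_1\langle n\rangle\qquad(n\in I,\ 0\leq t\leq T).
\end{equation}
Let $z$ solve \eqref{lin} on $I$, either with $z(0)=\bb$ and $h=0$, or with $z(0)=0$ and $h=\chi\bb$. Then for $t\leq T$,
\begin{equation}\label{upper}
|z_n(t)|\leq e^{(\omega+\delta)T}\quad(n\in I),\qquad|z_n(t)|\leq e^{-|n|/2}\quad(|n|\geq L).
\end{equation}
In the second case, in addition,
\begin{equation}\label{lower}
\Big|\int\chi(t-T+2\tau)\rho_1(t)\,dt\Big|\geq e^{(\omega-\delta)T}.
\end{equation}
\end{Lem}

\begin{proof}
Let $\Theta=\sup_{n,t}|z_n(t)|$. Lemma \ref{lem:speed}, with $\Gamma=C\langle n\rangle^{1/2}$ and $f=0$, gives $|z_n|\leq\Theta e^{-|n|}$ for $|n|\geq L$. Let $\tilde W_n$ equal $W_n$ for $|n|\leq L$ and $W_n^0$ otherwise. Then $1_{|n|\leq L}\,z$ solves \eqref{lin} on $\ZZ$ with coefficient $\tilde W$ and an additional source of norm at most $C\Theta e^{-L}$.

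The propagators of this equation over the intervals $[j\tau,(j+1)\tau]$ are within $C(\delta_1+g)$ of $M_0$. Choose an equivalent norm on $\ker\Pi_0$ in which $M_0$ has norm at most $e^{\omega\tau/2}$. For small $\delta_1$, it follows that all propagators within $[0,T]$ have norm at most $Ce^{(\omega+\delta/2)T}$. Therefore
\[
\Theta\leq Ce^{(\omega+\delta/2)T}\big(1+T\Theta e^{-L}\big),
\]
which gives \eqref{upper}. The additional source changes the solution by at most $e^{-L/2}$, so we may omit it in the proof of \eqref{lower}.

Consider the functional $z(0)\mapsto\int\chi\rho_1\,dt$ for the homogeneous equation with $W=W^0$ and $g=0$. By \eqref{mode}, it does not vanish on the range of $\Pi_0$. Its modulus is thus at least $c\|\Pi_0z(0)\|$ on a sufficiently narrow cone
\[
\|(\Id-\Pi_0)z\|\leq c_1\|\Pi_0z\|,
\]
defined with the equivalent norm. For small $\delta_1$, the same is true for the perturbed equation on the interval $[T-2\tau,T-\tau]$. Also for small $\delta_1$, each one-period propagator preserves the cone and multiplies $\|\Pi_0z\|$ on it by at least $e^{(\omega-\delta/2)\tau}$. By \eqref{excite} and continuity, the solution enters the cone after a fixed number of periods, with $\|\Pi_0z\|\geq c$. This proves \eqref{lower}.
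\end{proof}

\section{Probability of a breather in equilibrium}\label{sec:prob}

We now show that, on the exponential scale, the probability of following the breather for a time $T$ is limited only by its instability rate.

\begin{Thm}\label{thm:prob}
Fix $\delta\in(0,\omega/20)$ and $\delta_2>0$, and assume \eqref{param}. For large $T$, the stationary solution of \eqref{scaled} satisfies
\[
\Prb\big(\|r-R^0\|_*\leq\delta_2\big)\geq e^{-(\omega+3\delta)T}.
\]
\end{Thm}

\begin{Rmk}
The energy of the breather is of order $\eps^{-4}=o(T)$. To shield it from the thermal motion, we cool a segment of length about $T^{0.98}$, which costs another factor $e^{-o(T)}$. We first show that the segment stays cold for long enough. Then we insert the breather and adjust one coordinate of the initial datum.
\end{Rmk}

\subsection{A cold region}
In this subsection we use the \emph{original} variables. We combine a slowly varying temperature, as in the relative entropy method \cite{Yau}, with bounds that come from the stationarity of $\mu$, as in \cite{LLL}. Put
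\[
t_*=\eps T=T^{7/9},\qquad\ell=\lfloor T^{49/50}\rfloor,\qquad S=\ell^{4/5} .
\]
Since $\frac79<0.784<\frac89$, we have
\begin{equation}\label{scales}
t_*\log T=o(S),\qquad S=o(\eps^{-4}),\qquad\eps^{-4}+\ell\log T=o(T).
\end{equation}
Let $b=1/\theta$. Define $b_n=bT^{18}$ for $|n|\leq\ell$ and $b_n=b$ for $|n|\geq2\ell$, with $\log b_n$ linear in $|n|$ in between. Set
\[
E_n=\frac{p_n^2}2+V(r_n),\qquad Y=\sum_n(b_n-b)E_n\geq0,\qquad\nu=\mathcal Z^{-1}e^{-Y}\mu,
\]
where $\mathcal Z$ normalizes $\nu$. For $b'\geq b/2$, the integral $\int e^{-b'E_n+bFr_n}dr_n\,dp_n$ lies between $c/b'$ and $C/b'$. Consequently, the variables $x_n=b_nE_n$, which are independent under $\nu$, and the constant $\mathcal Z$ satisfy
\begin{equation}\label{static}
\int e^{x_n/2}d\nu\leq C,\qquad\mathcal Z\geq e^{-C\ell\log T}=e^{-o(T)}.
\end{equation}

\begin{Lem}\label{lem:cold}
Start \eqref{chain} from $\nu$. Let $\mathcal G$ be the event that for all $n\in I$,
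\[
\max\Big(p_n(0)^2,\ \sup_{t\leq t_*}V(r_n(t))\Big)\leq\frac{8(S+|n|^{1/5})}{b_n}.
\]
Then $\Prb_\nu(\mathcal G)\geq\frac12$ for large $T$.
\end{Lem}

\begin{proof}
Write $X_t=(r(t),p(t))$, and let $t^\sharp$ be the first time at which $Y(X_t)-Y(X_0)=S/6$. For any function $G\geq0$, the invariance of $\mu$ gives
\begin{equation}\label{transfer}
\E_\nu\big[1_{t\leq t^\sharp}G(X_t)\big]=\mathcal Z^{-1}\E_\mu\big[e^{-Y(X_0)}1_{t\leq t^\sharp}G(X_t)\big]\leq e^{S/6}\int G\,d\nu .
\end{equation}

\textbf{Step 1: The stopping time.} By It\^o's formula,
\[
dY=\mathcal J\,dt+\gamma\sum_n(b_n-b)(\theta-p_n^2)\,dt+d\mathcal M,\qquad\mathcal J=\sum_n(b_n-b_{n+1})p_nV'(r_{n+1}),
\]
where $d\langle\mathcal M\rangle=2\gamma\theta\sum_n(b_n-b)^2p_n^2\,dt$. We have $|b_n-b_{n+1}|\leq Cb_n\ell^{-1}\log T$ and $|V'|\leq C(V^{1/2}+V^{3/4})$. Hence
\[
|\mathcal J|\leq C\,\Xi\log T,\qquad\Xi=\frac1\ell\sum_{|n|\leq2\ell}\big(1+x_n^{5/4}\big).
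\]
By \eqref{static}, some $x_n$ with $|n|\leq2\ell$ exceeds $S$ with probability at most $C\ell e^{-S/2}$. Also,
\[
\int\exp\Big(\tfrac14S^{-1/4}x_n^{5/4}1_{x_n\leq S}\Big)d\nu\leq1+CS^{-1/4}.
\]
Since $\ell S^{-1/4}=S$, independence and Chebyshev's inequality give $\nu(\Xi>C_0)\leq e^{-S/3}$ for a suitable constant $C_0$. By the Cauchy--Schwarz inequality, $\int\Xi1_{\Xi>C_0}\,d\nu\leq Ce^{-S/6}$. Using \eqref{transfer} on this part of $\Xi$, we obtain
\[
\E_\nu\int_0^{t_*\wedge t^\sharp}|\mathcal J|\,dt\leq Ct_*\log T=o(S).
\]
The second term of $dY$ increases $Y$ by at most $\gamma T^{20}=o(1)$. By \eqref{transfer}, $\E_\nu\langle\mathcal M\rangle_{t_*\wedge t^\sharp}\leq C\gamma T^{20}e^{S/6}=o(1)$. Therefore $\Prb_\nu(t^\sharp\leq t_*)=o(1)$.

\textbf{Step 2: Uniform bounds.} The function $G_n=\exp(b_nV(r_n)/8)$ is differentiable in time, and
\[
|\dot G_n|\leq C(1+x_n+x_{n-1})^{5/4}e^{x_n/8}.
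\]
By \eqref{static} and \eqref{transfer}, $\E_\nu\sup_{t\leq t_*\wedge t^\sharp}G_n\leq Ct_*e^{S/6}$. So the bound on $V(r_n)$ fails before time $t^\sharp$ with probability at most $Ct_*\exp(-5S/6-|n|^{1/5})$. The sum of these probabilities over $n$ is $o(1)$. The bounds on $p_n(0)$ follow directly from \eqref{static}.
\end{proof}

\subsection{Shadowing the breather}
We return to the rescaled variables. Let $\bar X=(\bar r,\bar p)$ be the solution of Lemma \ref{lem:cold}. On $\mathcal G$, for $t\leq T$,
\begin{equation}\label{background}
|\bar r_n|\leq T^{-8}\quad(|n|\leq\ell),\qquad|\bar r_n|\leq C\eps|n|^{1/5}\quad(|n|\geq\ell/2),\qquad\|\bar r\|_*\leq C\eps S^{1/4}=o(1).
\end{equation}
For $|s|\leq T^{-6}$, let $X^s=(r^s,p^s)$ solve \eqref{scaled} with the same noise as $\bar X$ and with
\[
X^s(0)=\bar X(0)+Z^\eps(0)+s\bb .
\]
Here and below, $Z^\eps$ is restricted to $I$.

\begin{Lem}\label{lem:shadow}
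On $\mathcal G$ there is $s_*$ with $|s_*|\leq CT^{-7}$ and $\|r^{s_*}-R^0\|_*=o(1)$. Both bounds are uniform on $\mathcal G$.
\end{Lem}

\begin{proof}
The difference $z=(\rho,\pi)=X^s-\bar X-Z^\eps$ solves \eqref{lin} with $z(0)=s\bb$ and
\[
W=\int_0^1V_\eps''(\bar r+R^\eps+u\rho)\,du,\qquad h=\big(0,\ -3D^*[\bar rR^\eps(\bar r+R^\eps)]-gP^\eps\big)+h' .
\]
The term $h'$ is supported at the two ends of $I$, and $|h_n'|\leq Ce^{-|n|}$.

\textbf{Step 1: The tails.} Suppose that $\sup_n|z_n|\leq\eps$ up to some time, and let $|n|\geq\ell$. For $|m-n|\leq|n|/2$, \eqref{background} gives $|W_m|\leq\Gamma^2$ with $\Gamma=C\eps|n|^{1/5}$. By \eqref{scales}, $\Gamma T=Ct_*|n|^{1/5}=o(|n|)$. Lemma \ref{lem:speed}, with $f=C|n|^3e^{-|n|/2}$, shows that up to the same time
\begin{equation}\label{tails}
|z_n|\leq e^{-|n|/3}\qquad(|n|\geq\ell).
\end{equation}
By \eqref{background} and \eqref{tails}, the truncation $\tilde z=1_{|n|\leq\ell}\,z$ then solves \eqref{lin} on $\ZZ$ with $W=W^\eps$, $g=0$, and a source of norm at most $C(T^{-8}+\|\tilde z\|^2)$.

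\textbf{Step 2: The core.} Write $\tilde z_j=\tilde z(j\tau)$, and let $(j+1)\tau\leq T$. Suppose that $\|\tilde z_k\|\leq T^{-4}$ for all $k\leq j$. Step 1, Gronwall's inequality, and a continuity argument show that \eqref{tails} and $\|\tilde z\|\leq CT^{-4}$ hold on $[0,(j+1)\tau]$. They also give
\begin{equation}\label{recursion}
\|\tilde z_{k+1}-M_\eps\tilde z_k\|\leq CT^{-8}\qquad(k\leq j).
\end{equation}
By Proposition \ref{prop:breather}(2),
\begin{equation}\label{center}
\|(\Id-\Pi_\eps)\tilde z_{j+1}\|\leq C\eps^{-1}T\big(T^{-6}+T\cdot T^{-8}\big)=o(T^{-4}).
\end{equation}
Let $u_j(s)$ be the coordinate of $(-1)^j\Pi_\eps\tilde z_j$ along a real unit vector in the range of $\Pi_\eps$. It is continuous in $s$. By \eqref{center} and induction, the hypothesis of this step holds whenever $|u_k|\leq T^{-7}$ for all $k\leq j$. In that case, \eqref{recursion} gives
\begin{equation}\label{unstable}
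|u_{j+1}-e^{\omega_\eps\tau}u_j|\leq CT^{-8}.
\end{equation}

\textbf{Step 3: Shooting.} By \eqref{excite}, $u_0=c_\eps s$ with $|c_\eps|\geq c$. We construct nested compact intervals $\mathcal I_j$ such that $u_j(\mathcal I_j)=[-T^{-7},T^{-7}]$, starting from $\mathcal I_0=\{|u_0|\leq T^{-7}\}$. By \eqref{unstable}, the image $u_{j+1}(\mathcal I_j)$ contains $[-T^{-7},T^{-7}]$. Hence some compact subinterval $\mathcal I_{j+1}$ is mapped exactly onto it.

For $s_*\in\mathcal I_{T/\tau}$ we have $\sup_{n,t}|z_n|\leq CT^{-4}$. The claim now follows from \eqref{background} and the convergence $R^\eps\to R^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prob}]
Work on $\mathcal G$, and let $0<|s-s_*|\leq e^{-(\omega+2\delta)T}$. The quotient $(X^s-X^{s_*})/(s-s_*)$ solves \eqref{lin} with datum $\bb$, with $h=0$, and with $W$ equal to the average of $V_\eps''$ between $r^{s_*}$ and $r^s$. As long as $\sup_n|r_n^s-r_n^{s_*}|\leq e^{-\delta T/2}$, this coefficient satisfies \eqref{close}. We extend it by $W^0$ afterwards. Then \eqref{upper} improves the bound to $e^{-\delta T}$, so it holds on all of $[0,T]$. Thus $\|r^s-R^0\|_*\leq\delta_2$ for all these $s$.

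By Fubini's theorem and Lemma \ref{lem:cold}, there is a deterministic $|s|\leq T^{-6}$ such that
\begin{equation}\label{nuprob}
\Prb_\nu\big(\mathcal G,\ \|r^s-R^0\|_*\leq\delta_2\big)\geq e^{-(\omega+2\delta)T}.
\end{equation}

It remains to compare the initial laws. Let $\zeta$ be the shift $Z^\eps(0)+s\bb$, written in the original variables. Its components are bounded by $C\eps^{-1}e^{-|n|}$ for $r_n$ and by $C\eps^{-2}e^{-|n|}$ for $p_n$. On $\mathcal G$, the initial datum $X$ has $|r_n|\leq C\eps^{-1}(1+|n|)$ and $|p_n|\leq C\eps^{-2}(1+|n|)$. So the shift changes $\sum_n(E_n-Fr_n)$ by at most $C\eps^{-4}$. Since $Y\geq0$, the densities satisfy
\[
\mu(X+\zeta)\geq e^{-C\eps^{-4}}\mu(X)\geq e^{-C\eps^{-4}}\mathcal Z\,\nu(X)\geq e^{-o(T)}\nu(X).
\]
The theorem follows from \eqref{nuprob} and the change of variables $X\mapsto X+\zeta$.
\end{proof}

\section{Extensivity of the Lyapunov spectrum}\label{sec:proof}

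In this section we prove Theorem \ref{thm:main}. We apply Proposition \ref{prop:det} with one force at the beginning and one at the end of each breather. The parameter in Lemma \ref{lem:avg} will be a small displacement of the central particle. The list of breathers must not depend on this parameter, and so we detect them on a rounded version of the trajectory.

Fix $\delta\in(0,\omega/20)$, and take $\delta_1$ from Lemma \ref{lem:tangent}. Let $T$ be the smallest multiple of $2\tau$ with
\begin{equation}\label{Tchoice}
(\omega-5\delta)T\geq\tfrac12\log(1/\gamma).
\end{equation}
For small $\gamma$ we then have $\gamma\leq e^{-\omega T}$ and $N\geq12L$. Let $q$ be the stationary solution of \eqref{scaled} on $[0,t_1]$, where $t_1$ is a multiple of $T$.

A \emph{cell} is a pair $(x,k)$, where $x\leq N-3L$ is a positive multiple of $3L$ and $0\leq k<t_1/T$. There are at least $Nt_1/(6LT)$ cells. Each cell has two \emph{windows}: an entrance, with profile $\chi(t-kT)$, and an exit, with profile $\chi(t-kT-T+2\tau)$. We enumerate all windows by an index $j$, and denote by $x_j$ and $\chi_j$ their particles and profiles.

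The following definitions make sense for any continuous path $q$. Let
\[
\Sigma_j^sq=q+s\chi_j\be_{x_j},
\]
and let $s_j\in[0,\eta)$ be the remainder of $\int\chi_jq_{x_j}dt\big/\!\int\chi^2dt$ modulo $\eta$. The shift $\Sigma_j^s$ adds $s$ to $s_j$ modulo $\eta$, and it leaves the other remainders unchanged. The \emph{rounded path} is
\[
\tilde q=q-\sum_js_j\chi_j\be_{x_j}.
\]
Its increments $\tilde r=D\tilde q$ satisfy $|\tilde r_n-r_n|\leq\eta$. We call the cell $(x,k)$, and its two windows, \emph{active} if
\[
\|\tilde r_{x+\cdot}(kT+\cdot)-R^0\|_*\leq\delta_1/20 .
\]
By stationarity and Theorem \ref{thm:prob}, each cell satisfies
\begin{equation}\label{pactive}
\Prb(\text{the cell is active})\geq e^{-(\omega+3\delta)T}.
\end{equation}
In an active cell, $r$ itself is within $\delta_1/10$ of the translate of $R^0$ in the norm $\|\cdot\|_*$. Hence $W=V_\eps''(r)$ satisfies \eqref{close} after translation. Since $0.57\leq a_1\leq0.58$, on the support of an active $\chi_j$ we also have
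\begin{equation}\label{signs}
0.18\leq-r_{x_j}\leq1,\qquad0.18\leq r_{x_j+1}\leq1 .
\end{equation}

A solution of the linearized equation for $q$, multiplied by $e^{gt/2}$, solves $\ddot\xi+Q\xi=0$ with
\[
Q=D^*V_\eps''(r)D-g^2/4 .
\]
We apply Section \ref{sec:det} to this $Q$ and to the forces
\[
f_j(t)=\eta^{1/2}e^{\pm g(t-kT)/2}\chi_j(t)D^*\be_{x_j+1}.
\]
Here $j$ runs over the active windows, $(x_j,k)$ is the cell of $j$, and the sign is $+$ for an entrance and $-$ for an exit. This defines a ratio $\Delta_j$ for each active window.

First we check that a shift of size $\eta$ has little effect on probabilities, even on very small ones.

\begin{Lem}\label{lem:girsanov}
Let $\mathcal B$ be a measurable set of paths on which $|r_{x_j}|,|r_{x_j+1}|\leq2$ throughout the support of $\chi_j$. For $|s|\leq\eta$ and $\vartheta\in(0,1)$,
\[
\Prb(q\in\mathcal B)\leq C_\vartheta\,\Prb(\Sigma_j^sq\in\mathcal B)^{1-\vartheta}.
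\]
\end{Lem}

\begin{proof}
The path $\Sigma_j^sq$ has the same initial data as $q$. It solves \eqref{scaled} with $dB$ replaced by $dB+u\,dt$, where
\[
\sqrt{2\theta}\,\eta\,u=s(\ddot\chi_j+g\dot\chi_j)\be_{x_j}+D^*\big(V_\eps'(r+s\chi_jD\be_{x_j})-V_\eps'(r)\big).
\]
Set $u$ to zero from the first time in the support of $\chi_j$ at which $\max(|r_{x_j}|,|r_{x_j+1}|)\geq3$. Then $\int|u|^2dt\leq C$. By Girsanov's theorem, $B+\int u$ is a Brownian motion under a measure $\mathbb Q$, and each moment of $d\mathbb Q/d\Prb$ is bounded by a constant.

Let $q'$ be the solution driven by $B+\int u$, with the initial data of $q$. It coincides with $\Sigma_j^sq$ up to the stopping time. If $q'\in\mathcal B$, this time is never reached, and $q'=\Sigma_j^sq$. Thus
\[
\Prb(q\in\mathcal B)=\mathbb Q(q'\in\mathcal B)\leq\mathbb Q(\Sigma_j^sq\in\mathcal B),
\]
and H\"older's inequality finishes the proof.
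\end{proof}

\begin{Lem}\label{lem:cost}
Let $\mathcal A$ be the set of paths for which the window $j$ is active. For large $T$,
\[
\E\big[1_{\mathcal A}\log|\Delta_j|\big]\leq\delta T\,\Prb(\mathcal A).
\]
\end{Lem}

\begin{proof}
Fix a rounded path for which $j$ is active, and fix all remainders except $s=s_j$. The list of forces is then fixed, and $Q$ is a polynomial in $s$. Only $W_{x_j}$ and $W_{x_j+1}$ depend on $s$. By \eqref{signs}, for $|s|\leq2\eta$ and $\Im s\geq0$, both have imaginary part at most $-\chi_j\Im s$. Hence
\[
-\int\bar\xi\cdot(\Im Q)\xi\,dt\ \geq\ \Im s\int\chi_j|(D\xi)_{x_j+1}|^2dt\ \geq\ \frac{\Im s}\eta\Big|\int f_j\cdot\xi\,dt\Big|^2,
\]
where we used $e^{gT}\int\chi\leq1$. Lemma \ref{lem:avg} applies. So the set of $s\in[0,\eta)$ with $\log|\Delta_j|>u$ has measure at most $C\eta e^{-u/2}$.

Let $\mathcal B_u=\mathcal A\cap\{\log|\Delta_j|>u\}$ and $\vartheta=\delta/(32\omega)$. For any path $q$ and any $s\in[0,\eta)$, the path $\Sigma_j^sq$ has the same rounding as $q$ or as $\Sigma_j^\eta q$. Therefore
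\[
\frac1\eta\int_0^\eta\Prb(\Sigma_j^sq\in\mathcal B_u)\,ds\leq Ce^{-u/2}\big(\Prb(q\in\mathcal A)+\Prb(\Sigma_j^\eta q\in\mathcal A)\big)\leq Ce^{-u/2}\Prb(\mathcal A)^{1-\vartheta}.
\]
The last step is Lemma \ref{lem:girsanov} for the set $\Sigma_j^{-\eta}\mathcal A$ and $s=-\eta$. Applying the same lemma to $\mathcal B_u$, we find
\[
\Prb(\mathcal B_u)\leq\min\big(\Prb(\mathcal A),\ Ce^{-u/4}\Prb(\mathcal A)^{1-2\vartheta}\big).
\]
Integration over $u>0$ bounds the expectation by $\Prb(\mathcal A)\big(C+8\vartheta\log(1/\Prb(\mathcal A))\big)$. By \eqref{pactive}, $\log(1/\Prb(\mathcal A))\leq2\omega T$. The second factor is thus at most $C+\delta T/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J'$ be the submatrix of the response matrix whose rows are the active exits and whose columns are the active entrances. A force has no effect at earlier times, so $J'$ is block triangular with respect to $k$.

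Consider a diagonal block. By the choice of the exponential factors in $f_j$, the entry for the entrance at $x$ and the exit at $x'$ is
\[
\eta\int\chi(t-T+2\tau)\rho_{x'-x+1}(t)\,dt,
\]
where $(\rho,\pi)$ is the second solution of Lemma \ref{lem:tangent} for the cell $(x,k)$. By \eqref{lower}, the diagonal entries have modulus at least $\eta e^{(\omega-\delta)T}$. By \eqref{upper}, the moduli of the other entries in a column add up to at most $\eta$. Gershgorin's theorem gives
\[
|\det J'|\geq\big(\tfrac12\eta e^{(\omega-\delta)T}\big)^{\mathcal N},
\]
where $\mathcal N$ is the number of active cells.

We insert this in \eqref{detineq}, take expectations, and use Lemma \ref{lem:cost}:
\[
\E\log\|{\wedge^N}M\|\geq\big(\log(\eta/2)+(\omega-3\delta)T\big)\,\E\mathcal N .
\]
Since $\eta=T^{-5/9}\gamma^{1/2}$, the choice \eqref{Tchoice} makes the first factor at least $2\delta T-\log(2T)\geq1$. By \eqref{pactive},
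\[
\frac1{t_1}\E\log\|{\wedge^N}M\|\geq\frac{N}{6LT}e^{-(\omega+3\delta)T}.
\]
As $t_1\to\infty$, the left hand side tends to $\eps\sum_{i\leq N}(\lambda_i+\gamma/2)$. Using $\eps\leq1$ and the definition of $T$, we conclude that
\[
\frac1N\sum_{i=1}^N\lambda_i\ \geq\ \frac{c}{(\log1/\gamma)^3}\,\gamma^{\frac{\omega+3\delta}{2(\omega-5\delta)}}-\frac\gamma2 .
\]
Choose $\delta$ so that the exponent is less than $\min(\sigma,1)$. The right hand side then exceeds $\gamma^\sigma$ for small $\gamma$. None of the smallness conditions on $\gamma$ depends on $N$.
\end{proof}

\appendix

\section{Finite speed of propagation}\label{app:speed}

We record the usual iteration for lattice equations (cf.\ \cite{LLL}) in the form used above.

\begin{Lem}\label{lem:speed}
Let $z$ solve \eqref{lin} on $I\times[0,t']$, where $t'\leq T$ and $T\geq1$. Let $n\in I$, with $|n|$ larger than an absolute constant, and let
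\[
\max(g,1/|n|)\leq\Gamma\leq\frac{|n|}{1000T}.
\]
Assume that for all $m\in I$ with $|m-n|\leq|n|/2$,
\[
|W_m|\leq\Gamma^2,\qquad|z_m|\leq\Theta,\qquad|z_m(0)|+\int_0^{t'}|h_m|\,dt\leq f .
\]
Then $|z_n|\leq fe^{|n|/10}+\Theta e^{-|n|}$ on $[0,t']$.
\end{Lem}

\begin{proof}
Put $u_m=\Gamma|\rho_m|+|\pi_m|$, with $u_m=0$ outside $I$. Then $|z_m|/|n|\leq u_m\leq2|n||z_m|$. Let $k=\lfloor|n|/2\rfloor$. For $|m-n|<k$,
\[
u_m(t)\leq2|n|f+5\Gamma\int_0^t\max_{|m'-m|\leq1}u_{m'} .
\]
Iterating $k$ times, we get $|z_n|\leq2n^2\big(fe^{5\Gamma T}+\Theta(5\Gamma T)^k/k!\big)$. The claim follows from $k!\geq(k/e)^k$.
\end{proof}

\section{Some facts on the purely quartic lattice}\label{app:hill}

\begin{Lem}\label{lem:profile}
There is a positive sequence with $a_{1-n}=a_n\leq C10^{-|n|}$ and $0.57\leq a_1=\max_na_n\leq0.58$ such that
\[
a_n=a_{n-1}^3+2a_n^3+a_{n+1}^3 .
\]
For $w_n=3a_n^2$, the operator $K=w^{1/2}DD^*w^{1/2}$ on $\ell^2(\ZZ)$ is compact, positive, and injective. Its eigenvalues satisfy $\kappa_1=3>\kappa_2>1$ and $\kappa_3\leq0.64$. The eigenvector $v$ for $\kappa_2$ has $v_1\neq0$.
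\end{Lem}

\begin{proof}
Write $a_n=a_1x_n$ for $n\geq1$, so that $x_1=1$. The equations become $a_1^{-2}=3+x_2^3$ and
\[
x_n=\frac{x_{n-1}^3+2x_n^3+x_{n+1}^3}{3+x_2^3}\qquad(n\geq2).
\]
The right hand side maps the compact convex set $\{0\leq x_n\leq\bar x_n\}$, where $\bar x_n=0.4\cdot10^{2-n}$, into itself. Indeed, it is at most $0.38$ for $n=2$, and at most $335\bar x_n^3\leq\bar x_n$ for $n\geq3$. Schauder's theorem gives a fixed point, which is positive by induction. Since $3\leq3+x_2^3\leq3.064$ and $x_2\geq1/3.064$, we obtain the bounds on $a_1$, together with
\[
w_1\geq0.97,\qquad w_2\geq0.1,\qquad w_n\leq0.16\quad(n\geq2).
\]

The operator $K$ is compact because $w_n\to0$, and injective because $D^*$ is. After conjugation by $(-1)^n$, it has the entries $K_{nn}=2w_n$ and $K_{n,n+1}=\sqrt{w_nw_{n+1}}$. The positive vector $w^{1/2}a$ is an eigenvector with eigenvalue $3$. By the Perron--Frobenius theorem, this eigenvalue is the largest one and is simple.

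On unit vectors that vanish at $n=0$ and $n=1$, the quadratic form of $K$ is at most $4\cdot0.16$. Hence $\kappa_3\leq0.64$.

Finally, consider the invariant subspace $\{y_{1-n}=-y_n\}$, which is orthogonal to $w^{1/2}a$. Its element with $y_1=1$, $y_2=\frac13$, and $y_n=0$ for $n\geq3$ has the Rayleigh quotient
\[
\tfrac9{10}\Big(w_1+\tfrac23\sqrt{w_1w_2}+\tfrac29w_2\Big)>1.07 .
\]
Thus $\kappa_2>1$, and its eigenvector lies in this subspace. If it vanished at $n=1$, it would vanish at $n=0$, and then everywhere by the three-term recurrence.
\end{proof}

\begin{Lem}\label{lem:hill}
Let $\operatorname{tr}(\kappa)$ be the trace of the propagator of $\ddot\psi+\kappa\varphi^2\psi=0$ over $[0,\tau]$. Then
\[
|\operatorname{tr}(\kappa)|<2\quad(0<\kappa<1),\qquad\operatorname{tr}(\kappa)<-2\quad(1<\kappa<3),\qquad\operatorname{tr}(3)=-2 .
\]
For $\kappa\in(0,1)\cup(1,3]$, no nonzero even solution vanishes at $\tau/2$. For $1<\kappa<3$, the growing Floquet solution does not vanish at $0$.
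\end{Lem}

\begin{proof}
Let $\mathfrak c$ and $\mathfrak s$ be the solutions with data $(1,0)$ and $(0,1)$ at $t=0$. Since $\varphi^2$ is even and $\tau$-periodic, one has \cite[Chapter 1]{MW}
\[
\operatorname{tr}(\kappa)=-2+4\,\mathfrak c(\tau/2)\,\dot{\mathfrak s}(\tau/2)=2+4\,\dot{\mathfrak c}(\tau/2)\,\mathfrak s(\tau/2).
\]
For $\kappa=1$ we have $\mathfrak c=\varphi$, whose first positive zero is $\tau/2$. For $\kappa=3$ we have $\mathfrak s=-\dot\varphi$, and the first positive zero of $\dot{\mathfrak s}=\varphi^3$ is $\tau/2$.

We now use Sturm comparison. For $0<\kappa<3$, both $\mathfrak s$ and $\dot{\mathfrak s}$ are positive on $(0,\tau/2]$. For $0<\kappa<1$, $\mathfrak c$ is positive on $[0,\tau/2]$, and therefore $\dot{\mathfrak c}(\tau/2)<0$. For $1<\kappa\leq3$, $\mathfrak c$ has a zero in $(0,\tau/2)$. It has no second zero in $(0,\tau/2]$, because $\mathfrak s$ does not vanish there. Hence $\mathfrak c(\tau/2)<0$. These signs give all the claims except the last one.

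If the growing solution $\psi$ vanished at $0$, it would be odd. It would then be proportional to the decaying solution $\psi(-t)$, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. Schenker, and G. Stolz, \emph{Moment analysis for localization in random Schr\"odinger operators}, Invent. Math. 163 (2006), 343--413.

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem{Bax} P. H. Baxendale, \emph{Instability of a nonlinear oscillator with small friction and small additive noise}, arXiv:2606.11389.

\bibitem{BG} P. H. Baxendale and L. Goukasian, \emph{Lyapunov exponents for small random perturbations of Hamiltonian systems}, Ann. Probab. 30 (2002), 101--134.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal, and S. Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022), 429--516.

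\bibitem{BPP} G. Benettin, S. Pasquali, and A. Ponno, \emph{The Fermi--Pasta--Ulam problem and its underlying integrable dynamics: an approach through Lyapunov exponents}, arXiv:1801.05199.

\bibitem{BXY} A. Blumenthal, J. Xue, and Y. Yang, \emph{Lyapunov exponents for random perturbations of coupled standard maps}, arXiv:2004.10626.

\bibitem{EW} J.-P. Eckmann and C. E. Wayne, \emph{Liapunov spectra for infinite chains of nonlinear oscillators}, J. Stat. Phys. 50 (1988), 853--878.

\bibitem{Flach} S. Flach, \emph{Existence of localized excitations in nonlinear Hamiltonian lattices}, Phys. Rev. E 51 (1995), 1503--1507.

\bibitem{KPS} K. Kalgi and S. Punshon-Smith, \emph{Exact small-noise asymptotics of the top Lyapunov exponent for a stochastic Euler triad}, arXiv:2612.22883.

\bibitem{KS} S. Kotani and B. Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988), 403--429.

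\bibitem{LLL} O. E. Lanford, J. L. Lebowitz, and E. H. Lieb, \emph{Time evolution of infinite anharmonic systems}, J. Stat. Phys. 16 (1977), 453--461.

\bibitem{LLZ} Z. Liu, Z. Liu, and L. Zhang, \emph{Lyapunov exponents of volume-preserving stochastic flows: quantitative lower bounds and positivity criteria}, arXiv:2612.31843.

\bibitem{LPR} R. Livi, A. Politi, and S. Ruffo, \emph{Distribution of characteristic exponents in the thermodynamic limit}, J. Phys. A 19 (1986), 2033--2040.

\bibitem{MW} W. Magnus and S. Winkler, \emph{Hill's Equation}, Interscience, 1966.

\bibitem{MSH} J. C. Mattingly, A. M. Stuart, and D. J. Higham, \emph{Ergodicity for SDEs and approximations: locally Lipschitz vector fields and degenerate noise}, Stochastic Process. Appl. 101 (2002), 185--232.

\bibitem{PF} A. Patra and S. Flach, \emph{Thermalization of weakly nonintegrable FPUT and Toda dynamics: a Lyapunov spectrum perspective}, arXiv:2603.22806.

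\bibitem{Ruelle} D. Ruelle, \emph{Large volume limit of the distribution of characteristic exponents in turbulence}, Comm. Math. Phys. 87 (1982), 287--302.

\bibitem{ST} A. J. Sievers and S. Takeno, \emph{Intrinsic localized modes in anharmonic crystals}, Phys. Rev. Lett. 61 (1988), 970--973.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{Sinai} Ya. G. Sinai, \emph{A remark concerning the thermodynamical limit of the Lyapunov spectrum}, Internat. J. Bifur. Chaos 6 (1996), 1137--1142.

\bibitem{SC} Ya. G. Sinai and N. I. Chernov, \emph{Entropy of a gas of hard spheres with respect to the group of space-time translations}, Trudy Sem. Petrovsk. 8 (1982), 218--238.

\bibitem{Thouless} D. J. Thouless, \emph{A relation between the density of states and range of localization for one dimensional random systems}, J. Phys. C 5 (1972), 77--81.

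\bibitem{UAV} B. P. Uberuaga, M. Anghel, and A. F. Voter, \emph{Synchronization of trajectories in canonical molecular-dynamics simulations: observation, explanation, and exploitation}, J. Chem. Phys. 120 (2004), 6363--6374.

\bibitem{YS} V. A. Yakubovich and V. M. Starzhinskii, \emph{Linear Differential Equations with Periodic Coefficients}, Wiley, 1975.

\bibitem{Yoshimura} K. Yoshimura, \emph{Existence and stability of discrete breathers in Fermi--Pasta--Ulam lattices} (in Japanese), RIMS K\^oky\^uroku, no. 1989.

\bibitem{YD} K. Yoshimura and Y. Doi, \emph{Existence of odd, even, and multi-pulse discrete breathers in infinite Fermi--Pasta--Ulam lattices}, J. Differential Equations 298 (2021), 560--608.

\end{thebibliography}

\end{document}
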